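\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\pt}{\partial}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ef}{\mathbf{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Blowup for Energy-Supercritical Fractional NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite-time blowup for the focusing fractional NLS
$$
i \pt_t u = \Ds u - |u|^{2\sigma}u, \quad (t,x)\in\R\times\R^N,
$$
for all $s\in(0,1)$, all $N\geq1$ and all integers $\sigma\geq1$ for which the equation is energy-supercritical. The initial data are smooth and compactly supported, and the singularity forms at the self-similar rate, at a point or on a sphere. For $s<1/2$, where the known virial arguments fail, the result covers every integer $\sigma\geq1$ in every dimension $N\geq2$.

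The main step is the construction of infinitely many smooth self-similar profiles below the fractional Joseph--Lundgren exponent. It rests on a weighted energy estimate for a nonlocal, non-elliptic equation, and on a Liouville theorem derived from a difference equation in the complex plane.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper is about singularity formation for the initial-value problem
\begin{equation}\tag{fNLS}\label{fNLS}
i\pt_t u=\Ds u-|u|^{2\sigma}u,\qquad u(0)=u_0,\qquad u:[0,T)\times\R^N\to\C,
\end{equation}
where $N\geq1$, $s\in(0,1)$, $\sigma>0$, and $\Ds$ is the Fourier multiplier $|\xi|^{2s}$. Scaling leaves the $\dot H^{s_c}$-norm invariant, where
$$
s_c=\frac N2-\frac s\sigma .
$$
The problem is $L^2$-supercritical if $s_c>0$ and \emph{energy-supercritical} if $s_c>s$. Small values of $s$ are of particular interest in applications. The dispersion of gravity waves on deep water corresponds to $s=1/4$, and it underlies the models in \cite{MMT,IP}.

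Blowup is expected whenever $s_c\geq0$; see \cite{KSM} for numerical evidence. Boulenger, Himmelsbach and Lenzmann \cite{BHL} pointed to a general existence theorem for blowup solutions as an open problem. They proved finite-time blowup of radial solutions with negative energy for $N\geq2$, $1/2<s<1$, $0<s_c\leq s$ and $\sigma<2s$. Nguyen and Dinh \cite{ND} recently added the endpoint $s_c=0$. For $s_c=0$ there are also blowup results near the ground state, for the half-wave equation $s=1/2$ \cite{KLR,GL,Pa,KKP} and for $s$ close to $1$ \cite{La}.

All of these results need $s\geq1/2$ and $s_c\leq s$. For the virial method, the first restriction is structural: the virial $\Im\int\bar u\,\nabla\varphi\cdot\nabla u$ lives at the level of $H^{1/2}$, which the energy norm does not control when $s<1/2$. We know of no blowup theorem in the literature for smooth solutions of \eqref{fNLS} with $s<1/2$, and of no construction of a self-similar blowup profile for any $s<1$.

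We shall prove that \eqref{fNLS} has smooth blowup solutions whenever $s_c>s$ and $\sigma$ is an integer, with no further restriction on $s$ or $N$. We first construct exact self-similar solutions and then pass to compactly supported data. Throughout, $\sigma\geq1$ is an integer and
\begin{equation}\label{param}
\alpha=2s,\quad p=2\sigma+1,\quad m=\frac s\sigma,\quad d=\frac N2-s,\quad F(u)=|u|^{2\sigma}u .
\end{equation}
Thus $s_c>s$ is the same as $m<d$.

\subsection{Self-Similar Profiles}
Let $\kappa\in\R$ and $\Lambda=m+y\cdot\nabla$. The function
\begin{equation}\label{ss}
u(t,x)=\lambda(t)^{-m-i\kappa}\,Q\Big(\frac{x}{\lambda(t)}\Big),\qquad \lambda(t)=\big(\alpha(T-t)\big)^{1/\alpha},
\end{equation}
solves the equation in \eqref{fNLS} if and only if
\begin{equation}\label{P}
\Ds Q+\kappa Q-i\Lambda Q=F(Q)\quad\text{in }\R^N .
\end{equation}
We recall the classical formula $\Ds|y|^{-z}=\mu(z)|y|^{-z-\alpha}$ for $y\neq0$ and $-\alpha<\Re z<N$, where
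\begin{equation}\label{mu}
\mu(z)=4^s\,\frac{\Gamma(\frac z2+s)\,\Gamma(\frac{N-z}2)}{\Gamma(\frac z2)\,\Gamma(\frac{N-z}2-s)} .
\end{equation}
We put $c=\mu(m)$ and $v_*=c^{1/(2\sigma)}$, so that $v_*|y|^{-m}$ is a singular steady state of \eqref{fNLS}. The number $\mu(d)$ is the sharp constant in Hardy's inequality for $\Ds$. One says that $p$ lies below the \emph{Joseph--Lundgren exponent} if
\begin{equation}\label{JL}
p\,\mu(m)>\mu(d).
\end{equation}

\begin{theorem}\label{thm1}
Let $N\geq1$, $s\in(0,1)$, and let $\sigma\geq1$ be an integer with $s_c>s$. Assume \eqref{JL}, which holds automatically if $s_c\leq s+2$, and in particular if $N\leq4$. Then there are radial functions $Q_j\in C^\infty(\R^N)$ and numbers $\kappa_j\in\R$, $j=1,2,\ldots$, which solve \eqref{P} and have the following properties.
\begin{itemize}
\item[(i)] {\bf Decay:} For all $k\geq0$ we have $|\nabla^kQ_j(y)|\leq C_{j,k}\langle y\rangle^{-m-k}$, and $|y|^{m+i\kappa_j}Q_j(y)$ has a nonzero limit as $|y|\to\infty$.
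\item[(ii)] {\bf Concentration:} As $j\to\infty$, we have $\kappa_j\to0$, $\|Q_j\|_{L^\infty}\to\infty$, and $Q_j\to v_*|y|^{-m}$ locally uniformly in $\R^N\setminus\{0\}$.
\end{itemize}
\end{theorem}

\begin{remarks*}
1) No parameter of the equation is assumed to be small or large, and the proof uses no computer assistance.

2) For classical NLS ($s=1$), self-similar profiles have been constructed for small $s_c>0$, see \cite{BMR}, and with computer assistance in particular cases such as the cubic equation in $\R^3$ \cite{DS,DF}. Above the Joseph--Lundgren exponent, Merle, Rapha\"el and Rodnianski \cite{MRR} constructed type II blowup. These works rely on ODE methods for radial functions.
\end{remarks*}

\subsection*{Comments on the Proof of Theorem \ref{thm1}}
We smooth out the singular steady state by inserting a strongly concentrated regular steady state $U$ at the origin. Under \eqref{JL}, the function $U$ oscillates around the singular one, and so a matching condition changes sign infinitely often as the scale of $U$ shrinks. This mechanism is known from the ODE analysis of semilinear heat equations \cite{Tr,BQ,CRS} and wave equations \cite{BMW,Ki}. For \eqref{P}, two new difficulties arise.

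\subsubsection*{Lack of Ellipticity}
The symbol $|\xi|^{2s}+y\cdot\xi$ vanishes at arbitrarily high frequencies. For $s<1/2$ this happens arbitrarily close to $y=0$, and the term $y\cdot\nabla$, which ought to be a perturbation there, has higher order than $\Ds$. We apply the energy identity to a high-order time derivative of \eqref{ss}. The term $y\cdot\nabla$ then cancels exactly, and we gain $s$ derivatives uniformly at all scales (Lemma \ref{lem:reg}).

\subsubsection*{The Outer Problem}
We must control the solutions of \eqref{P} linearized at the singular steady state. The Mellin transform turns this nonlocal system into a system of difference equations. The product of the two unknowns solves a scalar equation, and counting zeros and poles gives the required nondegeneracy (Lemma \ref{lem:outer}).

These two facts enter a compactness argument in weighted spaces, in the style of Mazzeo and Pacard \cite{MP}. We take the steady state $U$ from Ao, Chan, Gonz\'alez and Wei \cite{ACGW}. Its nondegeneracy comes from the uniqueness theorem of Frank, Lenzmann and Silvestre \cite{FLS}.

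\subsection{Blowup for Compactly Supported Data}
The solutions \eqref{ss} have infinite mass, and \eqref{JL} can fail in high dimensions. Our second result removes both defects. Since $F$ is a polynomial in $u$ and $\bar u$, every $u_0\in H^\infty=\bigcap_kH^k(\R^N)$ generates a unique maximal solution $u\in C([0,T);H^\infty)$, which can be continued as long as it stays bounded in $L^\infty$.

For $1\leq n<N$, let $\Sigma_n=\mathbb S^{N-n}\times\{0\}\subset\R^{N-n+1}\times\R^{n-1}$ be the unit sphere of codimension $n$. We also put $\Sigma_N=\{0\}$.

\begin{theorem}\label{thm2}
Let $N\geq1$, $s\in(0,1)$, and let $\sigma\geq1$ be an integer with $s_c>s$. Then there is $u_0\in C^\infty_c(\R^N)$ such that the solution of \eqref{fNLS} blows up in finite time.

More precisely, let $n\leq N$ be a dimension in which Theorem \ref{thm1} applies to $s$ and $\sigma$; one can always take $n=\min\{N,4\}$. Let $(Q,\kappa)$ be one of the resulting profiles on $\R^n$. Then there are $u_0\in C_c^\infty(\R^N)$ with maximal time of existence $T<+\infty$ and constants $C,\delta'>0$ such that, with $\lambda=\lambda(t)$ as in \eqref{ss},
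\begin{equation}\label{asym}
\sup_{x\in\R^N}\Big|\lambda^{m+i\kappa}u(t,x)-Q\Big(\frac{\operatorname{dist}(x,\Sigma_n)}{\lambda}\Big)\Big|\leq C\lambda^{\delta'}\quad\text{for }t\in[0,T).
\end{equation}
In particular, $(2s(T-t))^{\frac1{2\sigma}}\|u(t)\|_{L^\infty}\to\|Q\|_{L^\infty}$ as $t\uparrow T$. Outside any neighborhood of $\Sigma_n$, all Sobolev norms of $u(t)$ stay bounded.
\end{theorem}

\begin{remarks*}
1) If $s<1/2$ and $N\geq2$, then $s_c-s\geq1-2s>0$. Hence \emph{every} equation \eqref{fNLS} with $s<1/2$, $N\geq2$ and polynomial nonlinearity has smooth blowup solutions. This includes the cubic equation in $\R^2$ with deep-water dispersion.

2) For $N=1$, the theorem applies to all $s<1/2$ and all integers $\sigma>2s/(1-2s)$. For the half-wave equation, it applies to all integers $\sigma\geq1$ if $N\geq3$, and to $\sigma\geq2$ if $N=2$.

3) The norms that we show to diverge are those of $L^\infty$ and hence of $H^k$ with $k>N/2$. We do not claim that the $H^s$-norm diverges. By scaling, the data can be made arbitrarily small in $H^s$.

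4) Theorem \ref{thm2} is an existence result and not a criterion like those of \cite{BHL}. It says nothing about the range $0\leq s_c\leq s$. We need $\sigma$ to be an integer because we differentiate $F$ many times.
\end{remarks*}

\subsection*{Comments on the Proof of Theorem \ref{thm2}}
At high regularity, the linearization at $Q$ is a compact perturbation of a dissipative operator, and its finitely many unstable directions are handled with Brouwer's theorem. This scheme is taken from \cite{MRRS}; see also \cite{Ki,Li}. The idea of placing a lower-dimensional singularity on a sphere is due to Rapha\"el \cite{Ra}. In our setting, the fractional Laplacians on $\R^N$ and $\R^n$ must be compared without loss of derivatives. For this we use Balakrishnan's formula, which is also the main tool in \cite{BHL}.

\subsection*{Notation and Conventions}
We identify $\C$ with $\R^2$ and write $(f,g)=\Re\int f\bar g$. Since $F$ is a gradient, $F'(u)$ is a real symmetric matrix. Radial functions are also regarded as functions of the radius. We set
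$$
D=d-m=s_c-s,\qquad \delta=\frac sp,\qquad \gamma=s_c+\delta,\qquad X^k=\dot H^\gamma(\R^N)\cap\dot H^k(\R^N),
$$
where $k>N/2+1$ is an integer, and $X^\infty=\bigcap_kX^k$. Note that $\delta<\min\{m,s\}$ and $0<\gamma<N/2$. The space $X^k$ is a Banach algebra, it embeds into $W^{1,\infty}$, and $C_c^\infty$ is dense in it. By a dyadic decomposition, any family of functions with uniform bounds
\begin{equation}\label{symb}
|\nabla^jQ(y)|\leq C_j\langle y\rangle^{-m-j}\quad\text{for all }j\geq0
\end{equation}
is precompact in every $X^k$. Constants implicit in $\lesssim$ may depend on $N,s,\sigma$ and on the number of derivatives involved.

\section{Estimates for the Profile Equation}

In this section and the next, we work under the hypotheses of Theorem \ref{thm1}.

\subsection{The Logarithmic Variable}
For radial $Q$, we write $Q(y)=|y|^{-m}v(\rho)$ with $\rho=\log|y|$. Then $\Lambda Q=|y|^{-m}v'$ and $\Ds Q=|y|^{-m-\alpha}Mv$, where $M=\mu(m-\pt_\rho)$ is the convolution operator with
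$$
Me^{(m-z)\rho}=\mu(z)e^{(m-z)\rho}.
$$
Equation \eqref{P} becomes
\begin{equation}\label{Pv}
Mv+e^{\alpha\rho}(\kappa-i\pt_\rho)v=F(v)\quad\text{on }\R .
\end{equation}
By Lemma \ref{lem:mu}, the operator $M-\langle\pt_\rho\rangle^\alpha$ has order $\alpha-1$, where $\langle\pt_\rho\rangle=(1-\pt_\rho^2)^{1/2}$. A shift of contour shows that the kernel $K$ of $M$ is smooth away from $0$, with
\begin{equation}\label{kernel}
|K^{(j)}(\rho)|\leq C_{j,b}\,e^{(m-b)\rho}\quad\text{for $|\rho|\geq1$ and every $b\in(-\alpha,N)$}.
\end{equation}
We call a weight $\varpi>0$ \emph{admissible} if $\log\varpi$ is Lipschitz with $-D\leq(\log\varpi)'\leq\delta$, and we set
$$
\|W\|_{j,\varpi}=\sum_{l\leq j}\sup_\R\frac{|W^{(l)}|}{\varpi}.
$$
From \eqref{kernel} we get $\|MW\|_{j,\varpi}\lesssim\|W\|_{j+2,\varpi}$. Moreover, we can pass to the limit in $MW$ along sequences that converge in $C^\infty_{\rm loc}$ and are dominated by $e^{\delta\rho}+e^{-D\rho}$.

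By \eqref{JL} and Lemma \ref{lem:mu}, the function $\mu-pc$ has exactly two zeros $d\pm i\omega$ in the strip $0<\Re z<2d$. They are simple, and $\omega>0$. We put
$$
\ef(\rho)=e^{(-D+i\omega)\rho},\quad\text{so that}\quad (M-pc)\ef=0 .
$$
Finally, we fix $\eta$ with $0<\eta<\min\{D/6,s\}$ and set $\beta=D-\eta$.

\subsection{A Weighted Energy Estimate}
The following estimate replaces elliptic regularity.

\begin{lemma}\label{lem:reg}
Let $\varpi$ be admissible and $\kappa\in[-1,1]$. Let $W:\R\to\C$ be smooth, with $\|W\|_{j,\tilde\varpi}<\infty$ for all $j$ and some admissible $\tilde\varpi$. Suppose that
$$
MW+e^{\alpha\rho}(\kappa-i\pt_\rho)W=H+f+e^{\alpha\rho}g,
$$
where either
\begin{itemize}
\item[(i)] $H=AW$, and $A(\rho)$ is a real symmetric matrix that is bounded together with all its derivatives, or
\item[(ii)] $H=F(W)$, and $W\in W^{1,\infty}(\R)$.
\end{itemize}
Then for every $j$ there is $j'$ such that
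$$
\|W\|_{j,\varpi}\leq C_j\big(\|W\|_{0,\varpi}+\|f\|_{j',\varpi}+\|g\|_{j',\varpi}\big).
$$
Apart from $j,N,s,\sigma$, the constant depends only on the bounds for $A$ in case (i), and on a bound for $\|W\|_{W^{1,\infty}}$ in case (ii).
\end{lemma}

\begin{proof}
Fix $\rho_0\in\R$ and let $\varphi=(e^{m(\rho-\rho_0)}+e^{-2D(\rho-\rho_0)})^{-1}$. Then $|\varphi^{(l)}|\lesssim\varphi$ and $\|\varphi\varpi\|_{L^2}\lesssim\varpi(\rho_0)$. The same holds for $\tilde\varpi$, so $\varphi W\in H^\infty(\R)$. No constant below depends on $\rho_0$.

\medskip
{\bf Step 1 (The Identity).} For a large integer $k$, let
$$
P(\pt_\rho)=\prod_{l=0}^{k-1}(\pt_\rho+i\kappa+l\alpha),\qquad Y=P(\pt_\rho)W,\qquad Z=(\pt_\rho+i\kappa+k\alpha)Y .
$$
We apply $P(\pt_\rho)$ to the equation and use $P(\pt_\rho)e^{\alpha\rho}=e^{\alpha\rho}P(\pt_\rho+\alpha)$. This gives
$$
MY-P(\pt_\rho)(H+f)=ie^{\alpha\rho}(Z+\tilde g),\qquad \tilde g=-iP(\pt_\rho+\alpha)g .
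$$
The right side is pointwise orthogonal to $Z+\tilde g$ in $\R^2$. Hence
\begin{equation}\label{ident}
\big(\varphi MY,\varphi(Z+\tilde g)\big)=\big(\varphi P(\pt_\rho)(H+f),\varphi(Z+\tilde g)\big).
\end{equation}

\medskip
{\bf Step 2 (Dispersive Term).} We have $\varphi M\varphi^{-1}=\langle\pt_\rho\rangle^\alpha+R$ with $R:H^s\to H^{1-s}$ bounded. To see this, split $K$ smoothly into a part supported in $[-2,2]$ and a part vanishing on $[-1,1]$. Conjugation by $\varphi$ changes the first part by an operator of order $\alpha-1$. The conjugate of the second part is smoothing by \eqref{kernel} and Schur's test, because $(\log\varphi^{-1})'$ takes values in $[-2D,m]\subset(m-N,m+\alpha)$.

Let $\tilde Y=\varphi Y$, so that $\varphi Z=(\pt_\rho+i\kappa+k\alpha-\varphi'/\varphi)\tilde Y$. We have $(\langle\pt_\rho\rangle^\alpha\tilde Y,\tilde Y')=0$ and $|(R\tilde Y,\tilde Y')|\lesssim\|\tilde Y\|_{H^s}^2$. Therefore
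$$
(\varphi MY,\varphi Z)\geq(k\alpha-C_0)\|\tilde Y\|_{H^s}^2-C_k\|\tilde Y\|_{H^s}\|\tilde Y\|_{L^2},
$$
where $C_0$ does not depend on $k$. In addition, $|(\varphi MY,\varphi\tilde g)|\lesssim\|\tilde Y\|_{H^s}\|\varphi g\|_{H^{k+1}}$.

\medskip
{\bf Step 3 (Remaining Terms).} In case (ii), put $A=F'(W)$. In both cases $A$ and $A'$ are bounded, and
$$
P(\pt_\rho)H=AY+r\quad\text{with}\quad\|\varphi r\|_{H^1}\lesssim\|\varphi W\|_{H^k}.
$$
In case (i) this is the Leibniz rule. In case (ii), $r$ and $r'$ are sums of products of $p$ derivatives of $W$ or $\bar W$, each of order at most $k$ and of total order at most $k+1$. Since $W$ and $W'$ are bounded, the Gagliardo--Nirenberg inequality for $W'$ bounds such a product in $L^2(I)$ by $C\|W\|_{H^k(I)}$ on every unit interval $I$. Summing over $I$ gives the claim.

By the symmetry of $A$, we have $(\varphi AY,\varphi Y')=-\frac12((\varphi^2A)'Y,Y)$. We also integrate by parts in the terms where $Y'$ is paired with $r$ or $P(\pt_\rho)f$. Thus the right side of \eqref{ident} is at most $C_kE^2$, where
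$$
E=\|\varphi W\|_{H^k}+\|\varphi f\|_{H^{k+1}}+\|\varphi g\|_{H^{k+1}} .
$$

\medskip
{\bf Step 4 (Conclusion).} Take $k>j$ with $k\alpha\geq C_0+1$. Then $\|\tilde Y\|_{H^s}\lesssim E$, and hence $\|\varphi W\|_{H^{k+s}}\lesssim E$. By interpolation, we may replace $\|\varphi W\|_{H^k}$ in $E$ by $\|\varphi W\|_{L^2}$. The Sobolev embedding at the point $\rho_0$ completes the proof.
\end{proof}

\subsection{A Liouville Theorem for the Outer Problem}
Linearizing \eqref{Pv} at $(v,\kappa)=(v_*,0)$ in the direction $(h+i\theta,\kappa)$ leads to the system
\begin{equation}\label{outer}
(M-pc)h=-e^{\alpha\rho}(\theta'+\kappa v_*),\qquad (M-c)\theta=e^{\alpha\rho}h' .
\end{equation}
Let $\mathcal B$ be the class of smooth functions that are $O(e^{-\beta\rho}+e^{\delta\rho})$ on $\R$ together with all their derivatives. Note that $\ef\notin\mathcal B$. The next lemma treats complex solutions and admits the mode $\ef$, but not its conjugate.

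\begin{lemma}\label{lem:outer}
Suppose that $h,\theta:\R\to\C$ and $\kappa\in\C$ solve \eqref{outer}, with $\theta\in\mathcal B$ and $h-a\ef\in\mathcal B$ for some $a\in\C$. Then $h=0$, $a=0$, $\kappa=0$, and $\theta$ is constant.
\end{lemma}

\begin{proof}
{\bf Step 1 (A Difference Equation).} Put $h_1=h'$ and $\theta_1=\theta'+\kappa v_*$. For $j\geq1$, put $h_{j+1}=(\pt_\rho+j\alpha)h_j$ and $\theta_{j+1}=(\pt_\rho+j\alpha)\theta_j$. Since $M-c$ annihilates constants, differentiation of \eqref{outer} yields
\begin{equation}\label{outerj}
(M-pc)h_j=-e^{\alpha\rho}\theta_{j+1},\qquad(M-c)\theta_j=e^{\alpha\rho}h_{j+1}\quad\text{for }j\geq1 .
\end{equation}
By \eqref{kernel}, $M$ preserves the property that all derivatives are $O(e^{(m-b)\rho})$ as $\rho\to+\infty$, as long as $-\alpha<b<N$. So each step in \eqref{outerj} gains a factor $e^{-\alpha\rho}$ until this limit is passed. We can therefore fix $j$ such that $h_j$, $\theta_j$ and their derivatives are $O(e^{(m-d-\alpha)\rho})$ as $\rho\to+\infty$, and such that $q=m+(j-1)\alpha>d$. The transforms
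$$
\widehat h(z)=\int_\R h_j\,e^{(z-m)\rho}\,d\rho,\qquad\widehat\theta(z)=\int_\R\theta_j\,e^{(z-m)\rho}\,d\rho
$$
converge for $d<\Re z<d+\alpha$. By our assumptions at $-\infty$, they extend to the strip
$$
\mathcal S=\{d-\eta<\Re z<d+\alpha\}.
$$
There $\widehat\theta$ is holomorphic, and $\widehat h$ is holomorphic except for at most a simple pole at $d-i\omega$. Both decay faster than any power of $|\Im z|$, uniformly in closed substrips. Transforming \eqref{outerj} and continuing analytically, we obtain for $d-\eta<\Re z<d$ that
\begin{equation}\label{diff}
\begin{aligned}
(\mu(z)-pc)\,\widehat h(z)&=-(q-z)\,\widehat\theta(z+\alpha),\\
(\mu(z)-c)\,\widehat\theta(z)&=(q-z)\,\widehat h(z+\alpha).
\end{aligned}
\end{equation}
(For the first identity, note that in this range $\widehat h$ is the transform of $h_j$ minus a multiple of $\ef$, and that $(M-pc)\ef=0$.) Hence the product $\Phi=\widehat h\,\widehat\theta$ satisfies
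$$
\Phi(z+\alpha)=g(z)\Phi(z),\qquad g(z)=-\frac{(\mu(z)-pc)(\mu(z)-c)}{(q-z)^2}.
$$

\medskip
{\bf Step 2 (Removing the Coefficient).} Let $z=b+i\xi$ with $d-\eta<b<d$, and let $\xi$ run from $-\infty$ to $+\infty$. By Lemma \ref{lem:mu}, $\Im\mu(z)$ has the sign of $\xi$, and $c<\mu(b)<pc$. Thus the arguments of $\mu-pc$, $\mu-c$ and $q-z$ change by $-2\pi$, $0$ and $-\pi$, respectively. The total change of $\arg g$ is zero. Since $g=|\xi|^{2\alpha-2}(1+O(|\xi|^{-1}))$, there is a holomorphic logarithm of $g$ in $d-\eta<\Re z<d$ with
$$
|\log g|\lesssim\log(2+|\xi|),\qquad|\Im\log g|\lesssim\langle\xi\rangle^{-1},
$$
locally uniformly in $b$. Let $\mathcal G$ be a primitive of $\log g$. Integration along vertical lines shows that $|\Re\mathcal G|\lesssim\log(2+|\xi|)$. For $z\in\mathcal S$ define
$$
\ell(z)=\frac{\pi}{2i\alpha^2}\int_{b-i\infty}^{b+i\infty}\frac{\mathcal G(w)\,dw}{\sin^2(\pi(z-w)/\alpha)},
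$$
where $b\in(d-\eta,d)$ is any number with $b<\Re z<b+\alpha$. This function is holomorphic in $\mathcal S$. Moving the contour across the double pole $w=z$ gives
$$
\ell(z+\alpha)-\ell(z)=\log g(z)\quad\text{for }d-\eta<\Re z<d .
$$
The kernel in the definition of $\ell$ decays exponentially in $|\Im(z-w)|$, and its total integral is the real number $1/\alpha$. Hence $\ell(z)=\alpha^{-1}\mathcal G(b+i\Im z)+O(\log(2+|z|))$. Consequently, $e^{-\ell}$ grows at most polynomially in closed substrips of $\mathcal S$.

\medskip
{\bf Step 3 (Conclusion).} The function $\Phi e^{-\ell}$ is $\alpha$-periodic and tends to zero as $\Im z\to\pm\infty$. It is therefore a rational function of $e^{2\pi iz/\alpha}$ which vanishes at $0$ and at $\infty$, and which has at most one pole, counted with multiplicity. So $\Phi\equiv0$. By \eqref{diff}, both factors of $\Phi$ vanish, that is, $h_j=\theta_j=0$.

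Suppose that $h_{l+1}=\theta_{l+1}=0$ for some $l\geq1$. Then $h_l$ and $\theta_l$ are multiples of $e^{-l\alpha\rho}$. If $l\alpha>D$, they vanish because they are $O(e^{-D\rho})$ at $-\infty$. If $l\alpha\leq D$, they vanish by \eqref{outerj}, because $c<\mu(m+l\alpha)<pc$. By descent, $h_1=\theta_1=0$. Thus $h$ is constant and $\theta=\theta(0)-\kappa v_*\rho$. Now \eqref{outer} reads $(c-pc)h=0$ and $\kappa v_*\mu'(m)=0$. Since $\mu'(m)>0$, the lemma follows.
\end{proof}

Let $\mathcal A$ be the set of $a\in\C$ for which \eqref{outer} has a \emph{real} solution $(h,\theta,\kappa)$ with $\theta\in\mathcal B$ and $h-\Re(a\ef)\in\mathcal B$. This is a real subspace of $\C$. It cannot contain both $1$ and $i$: since $\Re\ef-i\Re(i\ef)=\ef$, a complex combination of the two solutions would contradict Lemma \ref{lem:outer}. Hence
\begin{equation}\label{Aproper}
\mathcal A\neq\C .
\end{equation}

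\section{Self-Similar Profiles: Proof of Theorem \ref{thm1}}

Let $U=|y|^{-m}V(\rho)$ be the regular steady state from Appendix \ref{app:U}, and let $a_0\neq0$ be the amplitude from Proposition \ref{prop:V}. Fix $\rho_1$ with $V'(\rho_1)\neq0$. By \eqref{Aproper}, we can choose $L_0>0$ such that
$$
a_1=a_0e^{i\omega L_0}\notin\mathcal A .
$$
In what follows, $L_*$ is a large element of $L_0+\frac{2\pi}\omega\mathbb N$, and $L\in I_*=[L_*,L_*+\pi/\omega]$. We put
$$
V_L=V(\cdot+L),\qquad\Psi_L=e^{DL}V_L',\qquad\psi=\Re(a_1\ef).
$$
By Proposition \ref{prop:V}, as $L_*\to\infty$,
\begin{equation}\label{Psilim}
V_L\to v_*,\qquad\Psi_{L_*}\to\psi',\qquad\Psi_{L_*+\pi/\omega}\to-\psi'\quad\text{in }C^\infty_{\rm loc}(\R).
\end{equation}
We shall use the admissible weight
$$
\varpi_L(\rho)=\begin{cases}e^{\beta L}e^{\delta(\rho+L)}&\text{for }\rho\leq-L,\\ e^{-\beta\rho}&\text{for }-L\leq\rho\leq0,\\ e^{\delta\rho}&\text{for }\rho\geq0.\end{cases}
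$$
Since $|V^{(j)}|\lesssim\min\{e^{m\rho},e^{-D\rho}\}$ for $j\geq1$, we have for all $j\geq0$ that
\begin{equation}\label{source}
\begin{aligned}
e^{\alpha\rho}\big(1+|\Psi_L^{(j)}|+|\Psi_{L_*}^{(j)}|\big)&\lesssim e^{s\rho}\varpi_L&&\text{for }\rho\leq1,\\
|\Psi_L^{(j)}|+|\Psi_{L_*}^{(j)}|&\lesssim e^{-D\rho}&&\text{for }\rho\geq0 .
\end{aligned}
\end{equation}
When we apply Lemma \ref{lem:reg} to a source $e^{\alpha\rho}\Theta$, we always take $f=(1-\chi_+)e^{\alpha\rho}\Theta$ and $g=\chi_+\Theta$. Here $\chi_+$ is smooth, with $\chi_+=0$ for $\rho\leq0$ and $\chi_+=1$ for $\rho\geq1$.

\subsection{A Uniform Linear Estimate}
In the next lemma all objects belong to a sequence, whose index we suppress.

\begin{lemma}\label{lem:lin}
Let $L_*\to\infty$, $L\in I_*$, and let $\kappa_0\to0$ be real. Let the real symmetric matrices $A(\rho)$ and the complex functions $B(\rho)$ be uniformly bounded in every $W^{j,\infty}(\R)$. Assume that $A-F'(V_L)\to0$ and $B-V_L\to0$ uniformly on $(-\infty,R]$ for every $R$. Suppose that $\|W\|_{j,\varpi_L}<\infty$ for all $j$, that $\kappa,\nu,\nu_0\in\R$, and that
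\begin{gather}
MW+e^{\alpha\rho}(\kappa_0-i\pt_\rho)W-AW+e^{\alpha\rho}(\kappa B+i\nu\Psi_{L_*})=i\nu_0e^{\alpha\rho}\Psi_L,\label{lin}\\
\Re W(\rho_1-L)=0,\qquad\Im W(0)=0 .\label{norml}
\end{gather}
Then, after discarding finitely many members of the sequence,
$$
\|W\|_{j,\varpi_L}+|\kappa|+|\nu|\leq C_j|\nu_0|\quad\text{for all }j .
$$
If in addition $L=L_*+\pi/\omega$ and $\nu_0\neq0$, then $\nu/\nu_0\to-1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:reg}\,(i) and \eqref{source}, we have
\begin{equation}\label{upg}
\|W\|_{j,\varpi_L}\leq C_j\big(\|W\|_{0,\varpi_L}+|\kappa|+|\nu|+|\nu_0|\big).
\end{equation}
So it suffices to treat $j=0$. If the estimate fails, we can pass to a subsequence and normalize so that $\|W\|_{0,\varpi_L}+|\kappa|+|\nu|=1$ and $\nu_0\to0$. We take further subsequences without comment.

\medskip
{\bf Step 1 (Outer Region).} By \eqref{upg}, $W\to W_\infty\in\mathcal B$ in $C^\infty_{\rm loc}$ and $(\kappa,\nu)\to(\kappa_\infty,\nu_\infty)$. By \eqref{Psilim},
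\begin{equation}\label{limit}
MW_\infty-F'(v_*)W_\infty+e^{\alpha\rho}\big(\kappa_\infty v_*-iW_\infty'+i\nu_\infty\psi'\big)=0 .
\end{equation}
We have $F'(v_*)(h+i\theta)=pch+ic\theta$ for real $h,\theta$, and $(M-pc)\psi=0$. Hence $h=\Re W_\infty-\nu_\infty\psi$ and $\theta=\Im W_\infty$ solve \eqref{outer}. Thus $-\nu_\infty a_1\in\mathcal A$, which forces $\nu_\infty=0$. Lemma \ref{lem:outer} and $\Im W_\infty(0)=0$ then give $\kappa_\infty=0$ and $W_\infty=0$.

\medskip
{\bf Step 2 (Other Regions).} It follows that $\|W\|_{0,\varpi_L}\to1$. Choose $\rho_0$ with $|W(\rho_0)|\geq\frac12\varpi_L(\rho_0)$. By Step 1, $|\rho_0|\to\infty$. By \eqref{upg}, the functions $W(\rho_0+\cdot)/\varpi_L(\rho_0)$ converge in $C^\infty_{\rm loc}$ to some $\tilde W\neq0$. If $\rho_0\to-\infty$, all terms of \eqref{lin} with a factor $e^{\alpha\rho}$ disappear in the limit, by \eqref{source}. There are four cases.

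(a) If $\rho_0\to+\infty$, we divide \eqref{lin} by $e^{\alpha\rho}$ and find $\tilde W'=0$. Since $|\tilde W|\leq e^{\delta\rho}$ on $\R$, we get $\tilde W=0$.

(b) If $\rho_0\to-\infty$ and $\rho_0+L\to+\infty$, then $M\tilde W=F'(v_*)\tilde W$ and $|\tilde W|\leq e^{-\beta\rho}$. Neither $\mu-pc$ nor $\mu-c$ vanishes on the line $\Re z=d-\eta$. Taking the Fourier transform of $e^{\beta\rho}\tilde W$, we get $\tilde W=0$.

(c) If $\rho_0+L$ converges, then a translate of $\tilde W$ solves $M\tilde W=F'(V)\tilde W$, is $O(e^{-\beta\rho})$ with all its derivatives, and has real part zero at $\rho_1$. Proposition \ref{prop:V}\,(ii) gives $\tilde W=0$.

(d) If $\rho_0+L\to-\infty$, then $M\tilde W=0$ and $|\tilde W|\leq e^{\delta\rho}$. Since $\mu\neq0$ on the line $\Re z=m-\delta$, we get $\tilde W=0$.

This contradiction proves the estimate.

\medskip
{\bf Step 3 (The Right Endpoint).} Let $L=L_*+\pi/\omega$, and assume by linearity that $\nu_0=1$. By the estimate just proved, we can pass to the limit as in Step 1. By \eqref{Psilim}, we obtain \eqref{limit} with $\nu_\infty+1$ in place of $\nu_\infty$. Hence $\nu_\infty=-1$.
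\end{proof}

\subsection{The Equation with a Multiplier}
Let $\Xi(y)=|y|^{-m}\Psi_{L_*}(\log|y|)$. This is a multiple of a dilate of $\Lambda U$, so it satisfies bounds of the form \eqref{symb}. We study the problem
\begin{equation}\label{Pnu}
\begin{gathered}
\Ds Q+\kappa Q-i\Lambda Q-F(Q)+i\nu\,\Xi=0,\\
\Re v(\rho_1-L)=V(\rho_1),\qquad\Im v(0)=0,
\end{gathered}
\end{equation}
for radial $Q=|y|^{-m}v\in X^\infty$, real numbers $\kappa,\nu$, and $L\in I_*$. We look for a solution with $\nu=0$.

Let $S=y\cdot\nabla$. The equation expresses $SQ$ through $Q$, $\Ds Q$, $F(Q)$ and $\Xi$. Since $\Ds S=(S+\alpha)\Ds$, induction gives $S^jQ\in X^\infty$ for all $j$. Hardy's inequality $\||y|^{-\gamma}w\|_{L^2}\lesssim\|w\|_{\dot H^\gamma}$ then shows that $e^{-\delta\rho}v\in H^\infty(\R)$. For fixed $L_*$, the weight $\varpi_L$ is comparable to $e^{\delta\rho}$. Hence all norms $\|v\|_{j,\varpi_L}$ are finite. The same argument shows that, for large $k$, the quantity
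$$
\mathcal N=\|v-V_L\|_{2,\varpi_L}+|\kappa|+|\nu|
$$
is continuous on the set of solutions $(Q,\kappa,\nu,L)$ in the topology of $X^k\times\R^3$.

Let $\mathcal Z=\mathcal Z(L_*)$ be the set of solutions with $\mathcal N\leq e^{-(D-\eta/2)L}$. It contains the explicit solution
\begin{equation}\label{trivial}
v=V_{L_*},\qquad\kappa=0,\qquad\nu=e^{-DL_*}>0,\qquad L=L_* .
\end{equation}

\begin{lemma}\label{lem:Z}
If $L_*$ is large, then every element of $\mathcal Z$ has the following properties, with $C_j$ independent of $L_*$.
\begin{itemize}
\item[(i)] $\|v\|_{W^{j,\infty}}\leq C_j$ and $\|v-V_L\|_{j,\varpi_L}+|\kappa|+|\nu|\leq C_je^{-DL}$ for all $j$.
\item[(ii)] If $L=L_*+\pi/\omega$, then $\nu<0$.
\item[(iii)] The linearization of \eqref{Pnu} with respect to $(Q,\kappa,\nu)$ has trivial kernel in $X^\infty_{\rm rad}\times\R^2$.
\end{itemize}
Moreover, for fixed large $L_*$, the bounds \eqref{symb} hold uniformly on $\mathcal Z$, and $\mathcal Z$ is compact in $X^k\times\R^3$ for every $k$.
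\end{lemma}

\begin{proof}
{\bf Step 1 (Bounds for $v$).} Let $W=v-V_L$. Since $\varpi_L\leq e^{\beta L}$ for $\rho\leq0$, we have $|W|+|W'|\leq e^{-\eta L/2}$ there. For $\rho\geq0$ we have $|v|+|Mv|\lesssim e^{\delta\rho}$. Since $p\delta-\alpha=-s$, the equation gives
\begin{equation}\label{ode}
v'+i\kappa v=\nu\Psi_{L_*}-ie^{-\alpha\rho}\big(Mv-F(v)\big)=O(e^{-D\rho}+e^{-s\rho})\quad\text{for }\rho\geq0 .
\end{equation}
Thus $v$ and $v'$ are bounded on $\R$, uniformly in $L_*$. We apply Lemma \ref{lem:reg}\,(ii) with $\varpi=1$. The source $-i\nu e^{\alpha\rho}\Psi_{L_*}$ is controlled by \eqref{source}, because $|\nu|\varpi_L\lesssim1$ for $\rho\leq1$. We obtain $\|v\|_{W^{j,\infty}}\leq C_j$.

\medskip
{\bf Step 2 (Proof of (i)--(iii)).} Since $MV_L=F(V_L)$, the function $W$ solves \eqref{lin} and \eqref{norml} with
$$
\kappa_0=\kappa,\qquad A=\int_0^1F'(V_L+tW)\,dt,\qquad B=V_L,\qquad\nu_0=e^{-DL}.
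$$
An element of the kernel in (iii) solves the same system with $\kappa_0=\kappa$, $A=F'(v)$, $B=v$ and $\nu_0=0$. Its weighted norms are finite, by the argument used above for $v$. By Step 1 and the definition of $\mathcal Z$, Lemma \ref{lem:lin} applies in both situations, along any sequence of elements of $\mathcal Z(L_*)$ with $L_*\to\infty$. Since the sequence is arbitrary, (ii), (iii) and the case $j=0$ of (i) follow. The other cases of (i) follow from \eqref{upg}.

\medskip
{\bf Step 3 (Compactness).} Now constants may depend on $L_*$. By (i),
$$
|S^jQ|\lesssim\min\{|y|^{-m+\delta},|y|^{-m}\},\qquad|\Ds S^jQ|\lesssim|y|^{-m-\alpha}\quad\text{for all }j .
$$
This gives \eqref{symb} away from the origin. Near the origin we use that $S^jQ$ is the Riesz potential of
$$
\Ds S^jQ=(S+\alpha)^j\big(F(Q)-\kappa Q+i\Lambda Q-i\nu\Xi\big).
$$
Suppose that all $S^jQ$ are $O(|y|^{-b})$ near $0$, where $0<b\leq m-\delta$. Then the right side is $O(|y|^{-pb})$. Since $pb-\alpha=b-(p-1)(m-b)\leq b-2\delta$, all $S^jQ$ are $O(1+|y|^{-b+\delta})$. After finitely many steps, all $S^jQ$ are bounded. Similarly, if all $S^jQ$ are bounded in $C^a_{\rm loc}$, then the same identity bounds them in $C^{a+s}_{\rm loc}$. This proves \eqref{symb}. Hence $\mathcal Z$ is precompact, and it is clearly closed.
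\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
The assertion about \eqref{JL} is Lemma \ref{lem:mu}\,(iv). Fix a large $L_*$. Choose $k$ so large that Lemma \ref{lem:fred} applies to all $Q$ in a $W^{1,\infty}$-neighborhood of the profiles in $\mathcal Z$. Let
$$
\mathcal D=\{w\in X^k_{\rm rad}:\Ds w-i\Lambda w\in X^k\},
$$
with the graph norm. Problem \eqref{Pnu} is the zero set of a $C^1$ map from $\mathcal D\times\R^3$ to $X^k_{\rm rad}\times\R^2$. On this zero set, the topologies of $\mathcal D$ and $X^k$ agree. At a point of $\mathcal Z$, the derivative with respect to $(Q,\kappa,\nu)$ is Fredholm of index zero, by Lemma \ref{lem:fred}\,(i). It is injective by Lemma \ref{lem:fred}\,(ii) and Lemma \ref{lem:Z}\,(iii).

By the implicit function theorem, the nearby solutions form a curve parametrized by $L$. They lie in $X^\infty$ by Lemma \ref{lem:fred}\,(ii). For $L\in I_*$ they belong to $\mathcal Z$, because $\mathcal N$ is continuous and the inequality defining $\mathcal Z$ is strict by Lemma \ref{lem:Z}\,(i). Thus the projection $\mathcal Z\to I_*$ is a local homeomorphism. Since $\mathcal Z$ is compact and nonempty, it is a covering map.

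We lift $I_*$ to a path in $\mathcal Z$ that starts at \eqref{trivial}. The multiplier $\nu$ is positive at the start, and it is negative at the end by Lemma \ref{lem:Z}\,(ii). So $\nu=0$ somewhere on the path. This gives a radial solution of \eqref{P} which satisfies \eqref{symb}.

Finally, let $L_*\to\infty$. Lemma \ref{lem:Z}\,(i) shows that $\kappa\to0$ and $v\to v_*$ locally uniformly. The normalization in \eqref{Pnu} gives $\|Q\|_{L^\infty}\geq e^{m(L-\rho_1)}V(\rho_1)\to\infty$. By the uniform bound \eqref{ode}, the limit of $e^{i\kappa\rho}v(\rho)$ as $\rho\to+\infty$ exists, and it tends to $v_*\neq0$ as $L_*\to\infty$. This completes the proof of Theorem \ref{thm1}. \hfill$\qed$

\section{Blowup for Compactly Supported Data: Proof of Theorem \ref{thm2}}

For $n=\min\{N,4\}$ we have $s<n/2-m<s+2$, because $s+m<2$. So Theorem \ref{thm1} applies in this dimension, and it suffices to prove the second part of Theorem \ref{thm2}. Fix a profile $(Q,\kappa)$ on $\R^n$. In this section, $\gamma=n/2-m+\delta$ and $X=X^k$ refer to $\R^n$, and $k$ is so large that Lemma \ref{lem:fred} applies to
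$$
\LL=-i\Ds-(\Lambda+i\kappa)+iF'(Q).
$$

\subsection{Setup}
By Lemma \ref{lem:fred}, the essential growth bound of $e^{\tau\LL}$ is at most $-\delta$. Hence, in any half-plane $\Re z\geq-\delta+\epsilon$ with $\epsilon>0$, the spectrum of the complexified operator consists of finitely many eigenvalues of finite multiplicity, and the semigroup splits accordingly; see \cite[Section V.3]{EN}. Choose $\delta'\in(\delta/2,\delta)$ such that no eigenvalue has real part $-\delta'$. Then there are $\epsilon>0$, a projection $\Pi$ onto a finite-dimensional space $X_u$ that commutes with $\LL$, and an inner product on $X_u$ with norm $|\cdot|$, such that
\begin{equation}\label{split}
\|e^{\tau\LL}(1-\Pi)\|\lesssim e^{-(\delta'+\epsilon)\tau},\qquad\langle\LL a,a\rangle\geq(-\delta'+\epsilon)|a|^2\quad\text{for }\tau\geq0,\ a\in X_u .
\end{equation}
Since $C_c^\infty$ is dense in $X$, there is a linear map $E:X_u\to C_c^\infty(\R^n)$ with $\Pi E=\mathrm{id}$.

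Let $\ell=N-n$ and $\Sigma=\Sigma_n$. If $\ell\geq1$, write $x=(x',x'')\in\R^{\ell+1}\times\R^{n-1}$, $r=|x'|$ and $z=(r-1,x'')\in\R^n$. We only consider functions of $z$, a class that is preserved by the flow. If $\ell=0$, put $z=x$ and $r=1$. In both cases $\operatorname{dist}(x,\Sigma)=|z|$. Fix a real $\chi\in C_c^\infty(\{|z|<1/2\})$ with $\chi=1$ for $|z|\leq1/4$, and define a function on $\R^n$ by
$$
Ju=\chi\,r^{\ell/2}u .
$$
A \emph{cutoff} will mean a function $\zeta$ on $\R^N$ that vanishes near $\Sigma$ and satisfies $1-\zeta\in C_c^\infty$.

Let $\lambda_0>0$ be small and $T=\lambda_0^\alpha/\alpha$. Let $\lambda=\lambda(t)$ be as in \eqref{ss} and $\tau=-\log\lambda$, so that $\lambda(0)=\lambda_0$ and $dt=\lambda^\alpha d\tau$. For a solution $u$ of \eqref{fNLS}, we define $w$ by
$$
Ju(t,z)=\lambda^{-m-i\kappa}(Q+w)(\tau,z/\lambda).
$$
By \eqref{symb}, the function $w^0=(\chi(2\lambda_0\,\cdot)-1)Q$ satisfies $\|w^0\|_X\lesssim\lambda_0^\delta$. For $a\in X_u$ with $|a|\leq\lambda_0^{\delta'}$, we take the initial datum
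\begin{equation}\label{data}
u_0=r^{-\ell/2}\lambda_0^{-m-i\kappa}\big(Q+w^0+E(a-\Pi w^0)\big)(z/\lambda_0).
\end{equation}
It is smooth and supported in $\{|z|<1/4\}$, and $|\nabla^ju_0|\lesssim(\lambda_0+|z|)^{-m-j}$. At $t=0$ we have $\Pi w=a$ and $\|w\|_X\lesssim\lambda_0^{\delta'}$.

We follow the solution for $t<T$ as long as
\begin{gather}
|\Pi w|\leq\lambda^{\delta'},\label{B1}\\
\|w\|_X\leq\lambda^{\delta/2},\qquad\|u\|_{W^{1,\infty}(|z|\geq1/8)}\leq\lambda^{-m/2}.\label{B2}
\end{gather}
These bounds imply, for every cutoff $\zeta$,
\begin{equation}\label{typeI}
\|u\|_{L^\infty}+\lambda\|\nabla u\|_{L^\infty}\lesssim\lambda^{-m},\qquad\|\zeta u\|_{L^\infty}^{p-1}\leq C_\zeta\lambda^{-\alpha+\delta}.
\end{equation}
In particular, the solution cannot cease to exist before time $T$ while they hold. The constants below depend on $Q$, but not on $\lambda_0$ or $a$.

\subsection{Estimates in the Bootstrap Regime}

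\begin{lemma}\label{lem:far}
As long as \eqref{B2} holds, we have $\|\zeta u(t)\|_{H^j}\leq C_{\zeta,j}$ for every cutoff $\zeta$ and every $j\geq0$.
\end{lemma}

\begin{proof}
{\bf Step 1 (A Rough Bound).} Let $e_j=\lambda^j\|\nabla^ju\|_{L^2}$ for integers $j\geq0$. Since $m<n/2$, we have $e_j\lesssim1$ at $t=0$. By conservation of mass, $e_0\lesssim1$ at all times. The expression $\nabla^jF(u)-F'(u)\nabla^ju$ consists of products with $l\geq2$ differentiated factors. By the Gagliardo--Nirenberg inequality, such a product is bounded in $L^2$ by $C\|u\|_{L^\infty}^{p-l}\|\nabla u\|_{L^\infty}^{l-1}\|\nabla^{j-l+1}u\|_{L^2}$. Hence \eqref{typeI} gives
$$
\frac{de_j}{d\tau}\leq(C_0-j)e_j+C_j\sum_{l<j}e_l,
$$
with $C_0$ independent of $j$. Since $e_l\leq e_j^{l/j}e_0^{1-l/j}$, we get $e_j\lesssim1$ for all $j>C_0$. By interpolation, $\|u\|_{H^j}\lesssim\lambda^{-j}$ for all real $j\geq0$.

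\medskip
{\bf Step 2 (Iteration).} Suppose that, for some $b\geq0$,
\begin{equation}\label{iter}
\|\zeta u\|_{H^j}\leq C_{\zeta,j}(1+\lambda^{b-j})\quad\text{for all cutoffs $\zeta$ and all real $j\geq0$}.
\end{equation}
By Step 1, this is true for $b=0$. Given $\zeta$, let $\tilde\zeta$ be a cutoff that equals $1$ near $\operatorname{supp}\zeta$. Up to an operator that maps $L^2$ into $H^\infty$, the commutator $[\Ds,\zeta]$ is pseudodifferential of order $\alpha-1$. Also, $\zeta\Ds(1-\tilde\zeta)$ maps $L^2$ into $H^\infty$. Using $\zeta F(u)=\zeta F(\tilde\zeta u)$ and \eqref{typeI}, we find
\begin{align*}
\frac d{dt}\|\zeta u\|_{H^j}&\lesssim1+\|\tilde\zeta u\|_{H^{\max\{j+\alpha-1,0\}}}+\lambda^{-\alpha+\delta}\|\tilde\zeta u\|_{H^j}\\
&\lesssim\lambda^{-\alpha}\big(\lambda^\delta+\lambda^{b+\delta-j}\big).
\end{align*}
Since $\|\zeta u_0\|_{H^j}\lesssim1$, integration gives \eqref{iter} with $b+\delta/2$ in place of $b$. Thus \eqref{iter} holds for arbitrarily large $b$.
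\end{proof}

\begin{lemma}\label{lem:w}
As long as \eqref{B2} holds, we have $\pt_\tau w=\LL w+G$ with $\|G\|_X\lesssim\lambda^\delta$.
\end{lemma}

\begin{proof}
Let $\phi=Ju$ and $q=\chi\,(r^{-\ell\sigma}-1)\in C_c^\infty(\R^n)$. For $|z|\leq1/4$ we have $JF(u)=(1+q)F(\phi)$. By Lemma \ref{lem:far}, the difference of these two functions is bounded in every $H^j(\R^n)$, and $\|u\|_{H^j}\lesssim1+\|\phi\|_{\dot H^j}$. Together with Lemma \ref{lem:J}, this yields
$$
i\pt_t\phi=\Ds\phi-(1+q)F(\phi)+g,\qquad\|g\|_{H^j}\lesssim1+\|\phi\|_{\dot H^j}\quad\text{for }j\geq0 .
$$
We rescale and subtract \eqref{P}. This gives the equation for $w$, with
$$
G=i\big(F(Q+w)-F(Q)-F'(Q)w\big)+iq(\lambda\cdot)F(Q+w)-i\lambda^{m+\alpha+i\kappa}g(\lambda\cdot).
$$
The first term is $O(\|w\|_X^2)=O(\lambda^\delta)$ in $X$. For $j\in\{\gamma,k\}$, the $\dot H^j$-norm of the last term is at most $C\lambda^\alpha(\lambda^{j+m-n/2}+\|Q+w\|_{\dot H^j})\lesssim\lambda^\alpha$.

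It remains to treat the middle term. Since $q(0)=0$, the dyadic piece of $q(\lambda\cdot)Q$ where $\langle y\rangle\sim R\lesssim1/\lambda$ has norm $O(\lambda R^{1-\delta})$ in $X$. Hence $\|q(\lambda\cdot)Q\|_X\lesssim\lambda^\delta$. This controls all monomials of $F(Q+w)$ except $F(w)$. Finally, multiplication by $q(\lambda\cdot)$ is bounded on $X$, uniformly for $\lambda\leq1$. For the $\dot H^\gamma$-norm this follows by scaling, because $\gamma<n/2$, and for the $\dot H^k$-norm from the usual product estimate. So $\|q(\lambda\cdot)F(w)\|_X\lesssim\|w\|_X^p\lesssim\lambda^\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Duhamel's formula, \eqref{split} and Lemma \ref{lem:w} give $\|(1-\Pi)w\|_X\lesssim\lambda^{\delta'}$, because $\delta>\delta'$. With \eqref{B1} and Lemma \ref{lem:far}, we obtain
\begin{equation}\label{impr}
\|w\|_X\lesssim\lambda^{\delta'},\qquad\|u\|_{W^{1,\infty}(|z|\geq1/8)}\lesssim1 .
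\end{equation}
For small $\lambda_0$, both inequalities in \eqref{B2} are therefore strict. So the solution can leave the bootstrap regime only through equality in \eqref{B1}. At such a time,
$$
\frac12\frac d{d\tau}\big|\lambda^{-\delta'}\Pi w\big|^2\geq\epsilon-C\lambda^{\delta-\delta'}>0 .
$$
Suppose that the solution exits before time $T$ for every $a$ in the ball $|a|\leq\lambda_0^{\delta'}$. By the last inequality, the exit time depends continuously on $a$, and it is zero on the boundary of the ball. The value of $(\lambda_0/\lambda)^{\delta'}\Pi w$ at the exit time then defines a continuous retraction of the ball onto its boundary. This contradicts Brouwer's theorem. (If $X_u=\{0\}$, no exit is possible in the first place.)

Hence, for some $a$, the solution with datum \eqref{data} exists on $[0,T)$ and satisfies \eqref{impr} there. For $|z|\leq1/4$, estimate \eqref{asym} follows from \eqref{impr} and the bound $|r^{-\ell/2}-1|\,|Q(z/\lambda)|\lesssim\lambda^\delta$. For $|z|\geq1/4$, both terms in \eqref{asym} are $O(\lambda^m)$. In particular $\|u(t)\|_{L^\infty}\to\infty$ as $t\uparrow T$, so $T$ is the maximal time of existence. The last assertion of the theorem is Lemma \ref{lem:far}. \hfill$\qed$

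\appendix

\section{Auxiliary Estimates}

\begin{lemma}\label{lem:mu}
Let $0<m<d$. The function $\mu$ in \eqref{mu} is holomorphic for $-\alpha<\Re z<N$, has no zeros for $0<\Re z<2d$, and satisfies $\mu(2d-z)=\mu(z)$. Moreover, the following holds.
\begin{itemize}
\item[(i)] $\mu(b+i\xi)-\langle\xi\rangle^\alpha$ is a symbol of order $\alpha-1$ in $\xi$, locally uniformly in $b$.
\item[(ii)] $\mu'>0$ on $(0,d)$. The function $\xi\mapsto\mu(d+i\xi)$ is real and even, and its derivative is positive for $\xi>0$.
\item[(iii)] If $0<b<d$, then $\Im\mu(b+i\xi)$ has the sign of $\xi$.
\item[(iv)] If $d-m\leq2$, then \eqref{JL} holds.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\mu(z)=4^sG(z/2)G(d-z/2)$ with $G(w)=\Gamma(w+s)/\Gamma(w)$. The first assertions are immediate, and (i) follows from Stirling's series. For $\Re w>0$,
$$
(\log G)'(w)=\sum_{l\geq0}\Big(\frac1{l+w}-\frac1{l+w+s}\Big).
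$$
Hence $\log G$ is increasing and strictly concave on $(0,\infty)$, and $\pt_t|G(a+it)|>0$ for $a,t>0$. This gives (ii). Next, for $a,t>0$,
$$
\arg G(a+it)=\sum_{l\geq0}\int_0^s\frac{t\,dx}{(l+a+x)^2+t^2}.
$$
This quantity lies in $(0,\pi/2)$ and is strictly decreasing in $a$. Since $b/2<d-b/2$, we get $0<\arg\mu(b+i\xi)<\pi/2$ for $\xi>0$, which proves (iii). Finally, $p=(m+\alpha)/m$ implies $pG(m/2)=G(1+m/2)$. If $d-m\leq2$, then
$$
p\mu(m)=4^sG(1+m/2)\,G(d-m/2)>4^sG(d/2)^2=\mu(d).\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:fred}
Let $s_c>s$, $\kappa\in\R$ and $R>0$. There is $k_0=k_0(N,s,\sigma,R)$ such that the following holds for $k\geq k_0$ and $Q\in X^k$ with $\|Q\|_{W^{1,\infty}}\leq R$. Put $\LL_0=-i\Ds-(\Lambda+i\kappa)$ and $\LL=\LL_0+iF'(Q)$, with domain $\{w\in X^k:\LL_0w\in X^k\}$.
\begin{itemize}
\item[(i)] The operator $\LL$ is Fredholm of index zero, and it generates a strongly continuous semigroup with essential growth bound at most $-\delta$. The same holds on $X^k_{\rm rad}$.
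\item[(ii)] If $\LL_0Q+iF(Q)\in X^\infty$, then $Q\in X^\infty$. If $Q\in X^\infty$, $w\in X^k$ and $\LL w\in X^\infty$, then $w\in X^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
On its maximal domain, $\LL_0$ generates the group
$$
(e^{\tau\LL_0}w)(y)=e^{-(m+i\kappa)\tau}\big(e^{-i\alpha^{-1}(1-e^{-\alpha\tau})\Ds}w\big)(e^{-\tau}y),
$$
which multiplies the $\dot H^j$-norm by $e^{-(j-s_c)\tau}$. The operator $\LL$ is a bounded perturbation of $\LL_0$.

(i) The maps $w\mapsto F'(Q)w$ from $X^k$ to $\dot H^\gamma$ and $w\mapsto[\nabla^k,F'(Q)]w$ from $X^k$ to $L^2$ are compact. This follows from Rellich's theorem after approximating $F'(Q)$ in $X^k$ by functions in $C_c^\infty$. Regard $X^k$ as a real Hilbert space. Then there is a compact operator $\mathcal K$ with
$$
\langle(\LL-\mathcal K)w,w\rangle_{X^k}\leq-\delta\|w\|_{\dot H^\gamma}^2-\big(k-s_c-\|F'(Q)\|_{L^\infty}\big)\|\nabla^kw\|_{L^2}^2 .
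$$
For large $k$ we get $\|e^{\tau(\LL-\mathcal K)}\|\leq e^{-\delta\tau}$ for $\tau\geq0$. So $\LL-\mathcal K$ is invertible, and $e^{\tau\LL}-e^{\tau(\LL-\mathcal K)}$ is compact by Duhamel's formula.

(ii) Let $Y\in L^2$ be a partial derivative of order $k$ of $Q$ in the first case, and of $w$ in the second. Differentiating the equation, we find $(\LL-k)Y=f$. Here $f$ consists of a derivative of the source and of products of derivatives of order less than $k$. By the Gagliardo--Nirenberg inequality, $f\in H^1$ if $k$ is large. On both $L^2$ and $H^1$, the operator $\LL$ generates a semigroup with growth bound at most $s_c+C\|F'(Q)\|_{W^{1,\infty}}$. If $k$ exceeds this number, then $\LL-k$ is invertible on both spaces, and hence $Y\in H^1$. Now repeat the argument with $k+1$ in place of $k$.
\end{proof}

\begin{lemma}\label{lem:J}
In the notation of Section 4, let $\zeta$ be a cutoff with $\zeta=1$ for $|z|\geq1/8$. If $u\in H^\infty(\R^N)$ is a function of $z$ and $j\geq0$, then
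$$
\|J\Ds u-\Ds Ju\|_{H^j(\R^n)}\lesssim\|u\|_{H^j(\R^N)}+\|\zeta u\|_{H^{j+1}(\R^N)} .
$$
\end{lemma}

\begin{proof}
Let $\Delta_N$ and $\Delta_n$ be the two Laplacians. For $t>0$, let $R_N=(t-\Delta_N)^{-1}$ and $R_n=(t-\Delta_n)^{-1}$. The map $J$ is bounded on $H^j$. The factor $r^{\ell/2}$ removes the first-order term from $\Delta_N=\Delta_n+\frac\ell r\pt_r$, so that
$$
B:=\Delta_nJ-J\Delta_N=\Big(\chi\,\frac{\ell(\ell-2)}{4r^2}+[\Delta_n,\chi]\Big)r^{\ell/2}.
$$
Hence $\|Bu\|_{H^j}\lesssim\|u\|_{H^j}+\|\zeta u\|_{H^{j+1}}$. Balakrishnan's formula $\Ds=\frac{\sin\pi s}\pi\int_0^\infty t^{s-1}(1-t(t-\Delta)^{-1})\,dt$ gives
$$
J\Ds-\Ds J=\frac{\sin\pi s}\pi\int_0^\infty t^s\,(R_nJ-JR_N)\,dt .
$$
For $t\leq1$, the integrand has norm $O(t^{s-1})$ on $H^j$. For $t\geq1$, we use $R_nJ-JR_N=R_nBR_N$ and $\zeta R_N=R_N\zeta-R_N[\Delta_N,\zeta]R_N$. The resolvents have norm $t^{-1}$ on $H^j$ and norm $O(t^{-1/2})$ from $H^j$ to $H^{j+1}$. Therefore
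$$
\|R_nBR_Nu\|_{H^j}\lesssim t^{-2}\big(\|u\|_{H^j}+\|\zeta u\|_{H^{j+1}}\big).
$$
Since $0<s<1$, both parts of the integral converge.
\end{proof}

\section{The Regular Steady State}\label{app:U}

We assume the hypotheses of Theorem \ref{thm1} and use three known results.

\begin{itemize}
\item[(F1)] \cite[Propositions 2.1 and 3.1]{ACGW} Let $s\in(0,1)$, $N>2s$ and $p>\frac{N+2s}{N-2s}$. Then $\Ds U=U^p$ has a smooth, positive, radially decreasing solution on $\R^N$ with $|y|^mU(y)\to v_*$ as $|y|\to\infty$.
\item[(F2)] \cite[Theorem 1]{FLS} Let $N\geq1$ and $s\in(0,1)$, and let $\mathcal V$ be bounded, Lipschitz, radial and nondecreasing in $|y|$. If $w$ is a bounded radial solution of $\Ds w+\mathcal Vw=0$ that vanishes at infinity, and if $w(0)=0$, then $w\equiv0$.
\item[(F3)] \cite{Kr} Let $f\in L^1(\R)$, and assume that $1-\widehat f$ has no real zeros. Then the Wiener--Hopf operator $w\mapsto w-\mathbf 1_{\R_+}(f*w)$ is Fredholm on $L^2(\R_+)$. Up to sign, its index is the winding number of $1-\widehat f$.
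\end{itemize}

The condition on $p$ in (F1) is equivalent to $s_c>s$. By rescaled interior Schauder estimates, $U$ satisfies \eqref{symb}. Thus $V(\rho)=e^{m\rho}U(e^\rho)$ solves $MV=V^p$, and $V$ and all its derivatives are $O(\min\{e^{m\rho},1\})$.

\begin{prop}\label{prop:V}
The function $V$ has the following properties.
\begin{itemize}
\item[(i)] There is $a_0\in\C\setminus\{0\}$ such that $V-v_*-\Re(a_0\ef)$ and all its derivatives are $O(e^{-(D+2\eta)\rho})$ as $\rho\to+\infty$.
\item[(ii)] If $W:\R\to\C$ solves $MW=F'(V)W$, and $W$ and all its derivatives are $O(e^{-\beta\rho})$ on $\R$, then $W$ is a real multiple of $V'$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1 (Expansion).} The function $Y=V-v_*$ solves $(M-pc)Y=f$ with $|f|\lesssim Y^2$. The function $1/(\mu-pc)$ is a symbol of order $-\alpha$ on the line $\Re z=m$. Let $\mathcal E$ be the corresponding kernel, which is locally integrable. The only poles in $0<\Re z<2d$ are $d\pm i\omega$. Shifting the contour, we find $\mathcal E=O(e^{\delta\rho})$ for $\rho\leq-1$ and
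$$
\mathcal E=\Re(C\ef)+O(e^{-(D+3\eta)\rho})\quad\text{for }\rho\geq1,
$$
with some $C\in\C$. Since $Y$ is bounded, we have $Y=\mathcal E*f$.

Let $g_R=\min\{e^{3D\rho_+/4},R\}$ with $R\geq1$. Then $g_R(\rho)\leq e^{3D(\rho-\rho')_+/4}g_R(\rho')$. Since $Y\to0$ at $+\infty$, we get
$$
\sup g_R|Y|\leq C_1\sup g_RY^2\leq\tfrac12\sup g_R|Y|+C_2,
$$
with constants independent of $R$. Hence $f=O(e^{-3D\rho_+/2})$. Since $3\eta<D/2$, inserting this into $Y=\mathcal E*f$ gives $Y=\Re(a_0\ef)+O(e^{-(D+3\eta)\rho})$, where $a_0=C\int f/\ef\,d\rho$. All derivatives of the remainder are bounded for $\rho\geq0$, so interpolation yields the estimates in (i).

\medskip
{\bf Step 2 (Kernels).} Let $b=d\pm\eta$ and $q\in\{1,p\}$. Let $W$ be a real solution of $MW=qV^{p-1}W$ which is $O(e^{(m-b)\rho})$ on $\R$ with all its derivatives. Since $0<b<2d$, the function $w=|y|^{-m}W=O(|y|^{-b})$ satisfies
$$
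w=(-\Delta)^{-s}(qU^{p-1}w).
$$
Iterating this identity removes the singularity at the origin. So $w$ is bounded and continuous.

If $q=p$, then $w$ is a multiple of $\Lambda U$ by (F2), because $\Lambda U$ solves the same equation and $\Lambda U(0)\neq0$. This means that $W$ is a multiple of $V'$. If $q=1$, then $|w|/U$ tends to zero at infinity, because $b>m$. If $w\neq0$, this quotient is nonconstant and attains a positive maximum. That is impossible, since $U=(-\Delta)^{-s}(U^{p-1}U)$ and the Riesz kernel is strictly positive. Applying these two facts with $b=d-\eta$ to the real and imaginary parts of $W$, we obtain (ii).

\medskip
{\bf Step 3 (Nonvanishing of $a_0$).} Let $K_\pm$ be the Fourier multipliers $1/\mu(d\pm\eta-i\xi)$ on $L^2(\R)$, which have integrable kernels. Put
$$
T_\pm=1-K_\pm\,pV^{p-1}.
$$
An element of $\ker T_\pm$ lies in $H^\infty(\R)$, and it has the form $e^{(D\pm\eta)\rho}W$ with $MW=pV^{p-1}W$. By Step 2, $W$ is a multiple of $V'$. Suppose that $a_0=0$. Then $e^{(D\pm\eta)\rho}V'\in L^2$ by Step 1, so both kernels are one-dimensional. The symmetry $\mu(2d-z)=\mu(z)$ gives $K_-^*=K_+$. Hence $\ker T_-^*=\ker(1-pV^{p-1}K_+)$ is isomorphic to $\ker T_+$, and the index of $T_-$ must be zero.

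On the other hand, $pV^{p-1}-pc\,\mathbf 1_{\R_+}$ is bounded and tends to zero at $\pm\infty$. So $T_-$ is a compact perturbation of $1-pcK_-\mathbf 1_{\R_+}$. This operator is triangular with respect to $L^2(\R_-)\oplus L^2(\R_+)$. Its diagonal blocks are the identity and the Wiener--Hopf operator with symbol $(\mu-pc)/\mu$ on the line $\Re z=d-\eta$. By Lemma \ref{lem:mu}\,(iii) and $0<\mu(d-\eta)<pc$, this symbol has winding number $\pm1$. By (F3), $T_-$ is Fredholm of index $\pm1$. This contradiction shows that $a_0\neq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGW} W. Ao, H. Chan, M.\,d.\,M. Gonz\'alez, and J. Wei, \emph{Bound state solutions for the supercritical fractional Schr\"odinger equation}, Nonlinear Anal. \textbf{193} (2020); arXiv:1805.02915.

\bibitem{BMR} Y. Bahri, Y. Martel, and P. Rapha\"el, \emph{Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations}, Ann. Henri Poincar\'e \textbf{22} (2021).

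\bibitem{BMW} P. Bizo\'n, D. Maison, and A. Wasserman, \emph{Self-similar solutions of semilinear wave equations with a focusing nonlinearity}, Nonlinearity \textbf{20} (2007).

\bibitem{BHL} T. Boulenger, D. Himmelsbach, and E. Lenzmann, \emph{Blowup for fractional NLS}, J. Funct. Anal. \textbf{271} (2016); arXiv:1509.08845.

\bibitem{BQ} C. Budd and Y.-W. Qi, \emph{The existence of bounded solutions of a semilinear elliptic equation}, J. Differential Equations \textbf{82} (1989).

\bibitem{CRS} C. Collot, P. Rapha\"el, and J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. \textbf{260} (2019); arXiv:1605.07337.

\bibitem{DF} J. Dahne and J.-L. Figueras, \emph{Self-similar singular solutions to the nonlinear Schr\"odinger and the complex Ginzburg--Landau equations}, preprint (2024).

\bibitem{DS} R. Donninger and B. Sch\"orkhuber, \emph{Self-similar blowup for the cubic Schr\"odinger equation}, preprint (2024).

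\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{FLS} R.\,L. Frank, E. Lenzmann, and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. \textbf{69} (2016); arXiv:1302.2652.

\bibitem{GL} V. Georgiev and Y. Li, \emph{Blowup dynamics for mass critical half-wave equation in 3D}, J. Funct. Anal. \textbf{281} (2021); arXiv:2009.14789.

\bibitem{IP} A.\,D. Ionescu and F. Pusateri, \emph{Nonlinear fractional Schr\"odinger equations in one dimension}, J. Funct. Anal. \textbf{266} (2014).

\bibitem{Ki} J. Kim, \emph{Self-similar blow up for energy supercritical semilinear wave equation}, arXiv:2211.13699.

\bibitem{KKP} T. Kim, S. Kwon, and J. Park, \emph{A log-log upper bound on blow-up rates for the mass-critical half-wave equation}, arXiv:2607.28192.

\bibitem{KSM} C. Klein, C. Sparber, and P. Markowich, \emph{Numerical study of fractional nonlinear Schr\"odinger equations}, Proc. R. Soc. A \textbf{470} (2014).

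\bibitem{Kr} M.\,G. Krein, \emph{Integral equations on a half-line with kernel depending upon the difference of the arguments}, Uspekhi Mat. Nauk \textbf{13} (1958).

\bibitem{KLR} J. Krieger, E. Lenzmann, and P. Rapha\"el, \emph{Nondispersive solutions to the $L^2$-critical half-wave equation}, Arch. Ration. Mech. Anal. \textbf{209} (2013).

\bibitem{La} Y. Lan, \emph{Blow-up dynamics for $L^2$-critical fractional Schr\"odinger equations}, Int. Math. Res. Not. (2022).

\bibitem{Li} Z. Li, \emph{On stability of self-similar blowup for mass supercritical NLS}, arXiv:2304.02078.

\bibitem{MMT} A.\,J. Majda, D.\,W. McLaughlin, and E.\,G. Tabak, \emph{A one-dimensional model for dispersive wave turbulence}, J. Nonlinear Sci. \textbf{7} (1997).

\bibitem{MP} R. Mazzeo and F. Pacard, \emph{A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. \textbf{44} (1996).

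\bibitem{MRR} F. Merle, P. Rapha\"el, and I. Rodnianski, \emph{Type II blow up for the energy supercritical NLS}, Camb. J. Math. \textbf{3} (2015).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227} (2022).

\bibitem{ND} N.\,U.\,C. Nguyen and V.\,D. Dinh, \emph{Finite-time blow-up for the radial mass-critical fractional nonlinear Schr\"odinger equation}, arXiv:2611.22003.

\bibitem{Pa} J. Park, \emph{Finite-time blow-up for the mass-critical half-wave equation with negative energy}, arXiv:2607.28194.

\bibitem{Ra} P. Rapha\"el, \emph{Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}, Duke Math. J. \textbf{134} (2006).

\bibitem{Tr} W.\,C. Troy, \emph{The existence of bounded solutions of a semilinear heat equation}, SIAM J. Math. Anal. \textbf{18} (1987).

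\end{thebibliography}

\end{document}
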